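\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\NN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bx}{\ \ \ \ \ $\Box$}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Rem}[Th]{Remark}

\title{Homogeneity of Spectra of Multi-Frequency Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the spectrum of an analytic quasi-periodic Schr\"odinger
operator with positive Lyapunov exponent is homogeneous for every Diophantine
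frequency vector, which answers a question of Goldstein, Schlag and Voda.
We also bound the lengths of the gaps in terms of their labels, and extend
both results to operators on $\ZZ^{\nu}$ satisfying a large deviation estimate.
\end{abstract}

\section{Introduction.}
{\bf 1.1.}
A compact set $K\subset\RR$ is called {\em homogeneous} (in the sense of
Carleson) if for some $b>0$
$$
|K\cap(E-\delta,E+\delta)|\geq b\delta\qquad
(E\in K,\ \ 0<\delta\leq{\rm diam}(K)).
$$
Here $|\cdot|$ is Lebesgue measure. In the terminology of [Br] these are the
$1$-sets lying on the line.

Let $V$ be a real-valued analytic function on $\TT^{d}=\RR^{d}/\ZZ^{d}$, and
let $\omega\in\RR^{d}$ be {\em Diophantine}, that is, for some $a,\tau>0$
\begin{equation}\label{dio}
\dist(k\cdot\omega,\ZZ)\geq a|k|^{-\tau}\qquad(k\in\ZZ^{d}\setminus\{0\}).
\end{equation}
Consider the operators on $\ell^{2}(\ZZ)$
\begin{equation}\label{op1}
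(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+V(x+n\omega)\psi(n),\qquad x\in\TT^{d}.
\end{equation}
Their spectrum $\Sigma$ does not depend on $x$. We denote by $L(E)$ the
Lyapunov exponent and by $\NN(E)$ the integrated density of states.

We ask whether $\Sigma$ is homogeneous when $L$ is positive. For $d=1$ and
strongly Diophantine $\omega$ this was proved in [DGSV]; for small and for
subcritical potentials see [DGL] and [LYZZ]. Some arithmetic condition is
necessary, see [ALSZ]. For $d\geq2$, Goldstein, Schlag and Voda ([GSV1],
Th.~E) proved homogeneity for $\omega$ outside a null set. That set comes from
an elimination of resonances, depends on $V$ and is not described
arithmetically. They asked whether the result holds for all Diophantine
vectors. For generic trigonometric polynomials at large coupling $\Sigma$ is
an interval [GSV2], but in general it may be a Cantor set, since $V$ may depend
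on one variable only. The recent results at a fixed Diophantine frequency in
[HSY] and [CSZ] concern potentials with one phase variable.

Our first result answers the question. For $c,\sigma>0$ and $0<\delta<1$ put
$$
\varepsilon(\delta):=\exp\left(-\exp\left(c\,|\log\delta|^{\sigma}\right)\right).
$$
This function tends to zero faster than any power of $\delta$.
\begin{Th}\label{hom}
Let $\omega$ satisfy (\ref{dio}) and let $L_{0}>0$. There are
$c,\sigma,\delta_{0}>0$ such that
\begin{equation}\label{main}
|\Sigma\cap(E-\delta,E+\delta)|\geq\delta-\varepsilon(\delta)
\end{equation}
for all $0<\delta<\delta_{0}$ and all $E\in\Sigma$ with $L(E)\geq L_{0}$.
In particular, if $L>0$ on $\Sigma$, then $\Sigma$ is homogeneous.
\end{Th}
The lower bound in [GSV1] is $\delta/2$. The main term $\delta$ in (\ref{main})
cannot be increased, as one sees at an endpoint of a gap.

On a gap, i.e., a bounded component of $\RR\setminus\Sigma$, one has
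$\NN=k\cdot\omega$ modulo $1$ for a unique $k\in\ZZ^{d}$, called the {\em label}
of the gap. Theorem \ref{hom} rests on an estimate of gaps by their labels.
\begin{Th}\label{gap}
Let $\omega$ satisfy (\ref{dio}) and let $L_{0}>0$. There are $c,C,\alpha>0$
such that every gap $\Gamma$ with label $k$ and with
$\sup_{\Gamma}L\geq L_{0}$ satisfies
$$
|\Gamma|\leq C\exp(-c|k|^{\alpha}).
$$
\end{Th}
For small potentials and for the noncritical almost Mathieu operator such a
bound holds with $\alpha=1$, see [LYZZ]. Our proof gives only some $\alpha>0$.
\begin{Cor}\label{sum}
Let $\Sigma_{1},\Sigma_{2}$ be the spectra of two operators (\ref{op1}) with
Diophantine frequency vectors and everywhere positive Lyapunov exponents.
Then $\Sigma_{1}+\Sigma_{2}$, the spectrum of the corresponding separable
operator on $\ZZ^{2}$, is a finite union of intervals.
\end{Cor}
For sums of almost Mathieu spectra see [T].

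\medskip
\noindent
{\bf 1.2.}
We now pass to lattices of arbitrary dimension. Let $\Omega$ be a real
$d\times\nu$ matrix such that $\Omega\ZZ^{\nu}$ is dense in $\TT^{d}$, and let
\begin{equation}\label{op2}
(H(x)\psi)(n)=\sum_{n'\sim n}\psi(n')+V(x+\Omega n)\psi(n),\qquad n\in\ZZ^{\nu},
\end{equation}
where $n'$ runs over the $2\nu$ neighbours of $n$. Let $\{e_{n}\}$ be the
standard basis of $\ell^{2}(\ZZ^{\nu})$. The integrated density of states is
$$
\NN(E)=\int_{\TT^{d}}\langle e_{0},1_{(-\infty,E]}(H(x))e_{0}\rangle\,dx,
$$
and the common spectrum $\Sigma$ of the operators $H(x)$ is the support of
$d\NN$. We write $|n|$ for the maximum norm, $\Lambda_{N}:=\{n:\ |n|\leq N\}$
and $G(x,z):=(H(x)-z)^{-1}$. The resolvent of the restriction of $H(x)$ to
$\Lambda_{N}$ is denoted by $G_{N}(x,z)$. Matrix entries are written as
$G(x,z;n,n')$.

Positivity of the Lyapunov exponent is replaced by the following property.
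\begin{Def}\label{ld}
The family (\ref{op2}) satisfies the large deviation estimate on a compact
interval $J$, $|J|>0$, if there are $\gamma,\sigma\in(0,1)$ and $N_{0}$ such
that for all $E\in J$ and $N\geq N_{0}$ the inequalities
\begin{equation}\label{good}
\|G_{N}(x,E)\|\leq e^{N},\qquad\max_{|n|=N}|G_{N}(x,E;0,n)|\leq e^{-\gamma N}
\end{equation}
hold for $x$ outside a set of measure at most $e^{-N^{\sigma}}$.
\end{Def}
Let $\mu\in\RR^{\kappa}$ be the vector formed by all minors of $\Omega$,
including the empty minor $1$. Condition (\ref{dio}) is replaced by
\begin{equation}\label{dio2}
|k\cdot\mu|\geq a|k|^{-\tau}\quad\mbox{for all }k\in\ZZ^{\kappa}
\mbox{ with }k\cdot\mu\neq0,
\end{equation}
with some $a,\tau>0$. If $\nu=1$ or $d=1$, this follows from (\ref{dio}) for
the only column or row of $\Omega$.
\begin{Th}\label{gen}
Assume that the large deviation estimate holds on $J$. Then there are
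$A,C>0$ with the following property.

(i) If $E\in J$ and $\dist(E,\Sigma)\geq\eta$, where $0<\eta\leq1/3$, then
$$
\NN(E)=k\cdot\mu\quad\mbox{for some }k\in\ZZ^{\kappa}\mbox{ with }
|k|\leq C|\log\eta|^{A}.
$$

If (\ref{dio2}) holds as well, there are $c,\delta_{0}>0$ such that the
following is true for $0<\delta<\delta_{0}$.

(ii) Let $I=[E-\delta,E+\delta]\subset J$. Remove a longest one from the
components of $J\setminus\Sigma$ which meet $I$. The remaining ones have total
length at most $\varepsilon(\delta)$. In particular, (\ref{main}) holds if
$E\in\Sigma$.
\end{Th}
Let $V=\lambda v$ with $v$ analytic. The large deviation estimate is known to
hold on every compact interval in the following two cases.

(a) $d=\nu$, $\Omega={\rm diag}(\omega_{1},\dots,\omega_{\nu})$, and $v$ is
nonconstant on every line parallel to a coordinate axis. Here, given
$\beta>0$, one takes $\lambda\geq\lambda_{0}(v,\beta)$ and
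$\omega\in[0,1]^{\nu}$ outside a set of measure at most $\beta$. See [BGS] for
$\nu=2$ and [B2], [JLS] in general.

(b) $d=1$, the row $\Omega$ is Diophantine, $v$ is nonconstant and
$\lambda\geq\lambda_{0}(v,\Omega)$. See [L].
\begin{Cor}\label{multi}
The spectrum of (\ref{op2}) is homogeneous in case (b), and for almost every
admissible $\omega$ in case (a).
\end{Cor}
To our knowledge, homogeneity was not known for these classes of operators when
$\nu\geq2$.

The proofs start from the idea of [Br]: by Cartan's Lemma, the supremum of a
subharmonic function on a disk is controlled by its trace to any subset of
positive Hausdorff content. We apply this on very small disks to entries of
Green's function. It removes the exceptional set in Definition \ref{ld}
altogether, so that no further resonances have to be eliminated. As a
consequence, the spectral projection corresponding to a gap of length $\eta$
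is close, on the whole torus, to a rational function of degree
$|\log\eta|^{O(1)}$. The label is a topological invariant of this projection,
and B\'ezout's theorem bounds it.

\section{Remez Inequality and Decay of Green's Function.}
In Sections 2 and 3 we assume the large deviation estimate on $J$. The letters
$c,C$ stand for positive constants depending only on $V,\Omega,J$ and the
constants of Definition \ref{ld}. They may change from line to line.
Put $\DD_{r}:=\{\zeta\in\CC:\ |\zeta|<r\}$.

We need the following special case of the Remez type inequality of [Br].
(For subsets of a line it can also be deduced from the two constants theorem.)
\begin{Lm}\label{remez}
There is an absolute constant $\theta\in(0,1)$ such that
$$
\sup_{\DD_{1/4}}u\leq\theta\sup_{F}u
$$
for every nonpositive subharmonic $u$ on $\DD_{1}$ and every measurable
$F\subset(-1/4,1/4)$ with $|F|\geq1/8$.
\end{Lm}
{\bf Proof.}
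We may assume that $M_{2}:=\sup_{\DD_{1/4}}u>-\infty$. Theorem 1.1 of [Br],
applied with $r=1/2$, $M_{1}=0$, the disk $\DD_{1/4}$ and a compact subset of
$F$ of length at least $1/9$, states that $M_{2}\leq\sup_{F}u-C_{0}M_{2}$ with
an absolute $C_{0}>0$. Take $\theta=1/(1+C_{0})$.\bx
\begin{Lm}\label{torus}
Let $0<r\leq1$, $0<\epsilon\leq1$, and let $f$ be a $\ZZ^{d}$-periodic
holomorphic function in $\{x\in\CC^{d}:\ |{\rm Im}\,x|<r\}$ with $|f|\leq M$.
Assume that $|f|\leq\epsilon M$ on $\TT^{d}\setminus B$, where $B$ is a Borel
set whose measure is less than that of a Euclidean ball of radius $r/8$.
Then $|f|\leq\epsilon^{\theta}M$ on $\TT^{d}$.
\end{Lm}
{\bf Proof.}
Fix $x_{0}\in\TT^{d}$. Integration in polar coordinates gives a real unit vector
$v$ such that $\{s\in(0,r/4):\ x_{0}+sv\in B\}$ has length less than $r/8$.
Apply Lemma \ref{remez} to $u(\zeta)=\log(|f(x_{0}+r\zeta v)|/M)$.\bx

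\medskip
We record three elementary facts. First,
$\|H(x)-H({\rm Re}\,x)\|\leq C|{\rm Im}\,x|$ near the real torus. So if
$0<s\leq1$ and $\dist(z,\Sigma)\geq s$, then $G(x,z)$ is holomorphic in $x$ and
\begin{equation}\label{strip}
\|G(x,z)\|\leq2/s\qquad\mbox{for }|{\rm Im}\,x|<cs.
\end{equation}
Second, the Neumann series in powers of the off-diagonal part of $H$ gives
\begin{equation}\label{neu}
|G(x,E+it;0,n)|\leq\frac{2}{t}\left(\frac{2\nu}{t}\right)^{|n|}\qquad
(x\in\TT^{d},\ E\in\RR,\ t\geq4\nu).
\end{equation}
Third, the vector $\phi=G_{N}(x,z)e_{0}$, extended by zero, satisfies
\begin{equation}\label{res}
(H(x)-z)\phi=e_{0}+w,\qquad\|w\|\leq CN^{\nu}\max_{|n|=N}|G_{N}(x,z;0,n)|.
\end{equation}
\begin{Prop}\label{green}
Let $E\in J$, $m\geq1$ and $t\geq e^{-m}$. Then for every $x\in\TT^{d}$
$$
|G(x,E+it;n,n')|\leq e^{-c|n-n'|}\qquad\mbox{if }\ |n-n'|\geq Cm^{1/\sigma}.
$$
\end{Prop}
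{\bf Proof.}
Since $G(x,z;n,n')=G(x+\Omega n,z;0,n'-n)$, it suffices to treat the entries
$(0,n)$. By (\ref{neu}) we may assume $t\leq4\nu$. Put $z=E+it$ and $N=|n|-1$.
Thus $N^{\sigma}/m$ is as large as we wish.

Let $J_{x}$ be the set of energies in $J$ for which (\ref{good}) fails.
By Fubini's theorem and Chebyshev's inequality, $|J_{x}|\leq e^{-N^{\sigma}/2}$
for $x$ outside a Borel set $B$ of measure at most $|J|e^{-N^{\sigma}/2}$.
Fix $x\notin B$.

Let $h$ be the harmonic measure of the upper half-plane at $z$. Since $E\in J$
and $t\leq4\nu$, we have $h(J)\geq2c_{0}$ with $c_{0}>0$ depending only on
$|J|$ and $\nu$. The density of $h$ is at most $1/(\pi t)$, so that
$h(J_{x})\leq e^{m}|J_{x}|\leq c_{0}$.

Take $n''$ with $|n''|=N$ and put $g(s)=G_{N}(x,s;0,n'')$. This is a rational
function with real poles. Therefore
$$
\log|g(z)|\leq\int\log|g|\,dh\leq-c_{0}\gamma N+\int\log^{+}|g|\,dh.
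$$
Let $\lambda_{j}$ be the eigenvalues of the restriction of $H(x)$ to
$\Lambda_{N}$. Then $|g(s)|^{1/2}\leq\sum_{j}|s-\lambda_{j}|^{-1/2}$ and
$\int|s-\lambda_{j}|^{-1/2}dh(s)\leq3t^{-1/2}$. By Jensen's inequality
$$
\int\log^{+}|g|\,dh\leq2\log\left(1+3(2N+1)^{\nu}e^{m/2}\right)\leq m+C\log N.
$$
Hence $|g(z)|\leq e^{-c_{0}\gamma N/2}$, and in (\ref{res}) we have
$\|w\|\leq e^{-cN}$. Now $G(x,z)e_{0}=\phi-G(x,z)w$, $\phi(n)=0$, and the matrix
$G(x,z)$ is symmetric. We obtain
$$
|G(x,z;0,n)|\leq e^{m-cN}\qquad(x\in\TT^{d}\setminus B).
$$
By (\ref{strip}) we can apply Lemma \ref{torus} to $f=G(\cdot,z;0,n)$ with
$r=ce^{-m}$ and $M=2e^{m}$. The condition on $B$ holds because $N^{\sigma}/m$ is
large. Thus $|G(x,z;0,n)|\leq2e^{m-\theta cN}$ for all $x\in\TT^{d}$, which
implies the result.\bx
\begin{Rem}
{\rm Bounds at complex energies which hold for all phases were deduced from
large deviation estimates in [SS], for use in quantum dynamics.}
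\end{Rem}
Until the end of Section 3 we fix $E\in J$ and $0<\eta\leq1/3$ with
$\dist(E,\Sigma)\geq\eta$, and put
$$
\ell:=|\log\eta|,\qquad P(x):=1_{(-\infty,E]}(H(x)).
$$
The entries of $P$ are real and bounded by $1$. We show that they decay at a
rate which does not depend on $\eta$.
\begin{Prop}\label{proj}
There is $C_{1}\geq1$ such that, with $R:=C_{1}\ell^{1/\sigma}$,
$$
|P(x;n,n')|\leq e^{-c|n-n'|}\qquad(x\in\TT^{d},\ \ |n-n'|\geq R).
$$
\end{Prop}
{\bf Proof.}
We again consider the entries $(0,n)$. Proposition \ref{green} with
$m=\log(16/\eta)$ gives $|G(x,E+it;0,n)|\leq e^{-c|n|}$ for $t\geq\eta/16$.
The function
$$
u(\zeta)=\log\left(\frac{\eta}{2}\,|G(x,E+i\eta\zeta/2;0,n)|\right)
$$
is subharmonic and nonpositive on $\DD_{1}$, and $u\leq-c|n|$ on $[1/8,1/4)$.
By Lemma \ref{remez}, $|G(x,E+it;0,n)|\leq2e^{\ell-\theta c|n|}$ for
$0\leq t\leq\eta/16$. It remains to insert these two bounds for $t\leq4\nu$,
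and (\ref{neu}) for $t\geq4\nu$, in the formula
$$
P(x)=\frac12-\frac1\pi\int_{0}^{\infty}{\rm Re}\,G(x,E+it)\,dt.\qquad\Box
$$

The projection $P(x)$ is the Riesz integral of $G(x,z)$ over a rectangle of
bounded length which passes through $E$ and stays at distance at least $\eta$
from $\Sigma$. Differentiating under the integral sign we get
\begin{equation}\label{der}
\|\partial_{x}^{j}P\|\leq C(j)\,e^{(j+1)\ell}
\end{equation}
for every partial derivative of order $j$. We will use several times Landau's
inequality
$\|f'\|_{\infty}^{2}\leq4\|f\|_{\infty}\|f''\|_{\infty}$ for real periodic
functions of one variable. Together with (\ref{der}) and Proposition \ref{proj}
it shows that all derivatives of $P(x;0,n)$ decay exponentially in $n$, and that
\begin{equation}\label{all}
|P(x;n,n')|+|\nabla_{x}P(x;n,n')|\leq e^{CR-c|n-n'|}
\qquad\mbox{for all }x,n,n'.
\end{equation}

\section{Estimate of Gap Labels.}
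In this section we prove part (i) of Theorem \ref{gen}. We first recall the gap
labelling theorem in the form we need.

Let ${\cal A}$ be the algebra of families of matrices $X(x;n,n')$,
$x\in\TT^{d}$, $n,n'\in\ZZ^{\nu}$, such that
$X(x;n,n')=X(x+\Omega n;0,n'-n)$ and such that $X(\cdot;0,n)$ is smooth and
decays, with all its derivatives, faster than any power of $|n|$. This is the
smooth noncommutative torus corresponding to the skew-symmetric matrix
$$
\Theta=\left(\begin{array}{cc}0&\Omega\\-\Omega^{T}&0\end{array}\right).
$$
Its trace is ${\cal T}(X)=\int_{\TT^{d}}X(x;0,0)\,dx$, and its derivations are
$$
\partial_{l}X=\frac{1}{2\pi}\frac{\partial X}{\partial x_{l}}\ \ (l\leq d),\qquad
(\partial_{d+l}X)(x;n,n')=i(n'_{l}-n_{l})X(x;n,n')\ \ (l\leq\nu).
$$
For a projection $X\in{\cal A}$ and a set $S\subset\{1,\dots,d+\nu\}$ of even
cardinality $j$ put
$$
\ch_{S}(X):=\sum_{\pi}\sgn(\pi)\,
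{\cal T}(X\,\partial_{\pi_{1}}X\cdots\partial_{\pi_{j}}X),
$$
where $\pi$ runs over the orderings of $S$. Thus
$\ch_{\emptyset}(X)={\cal T}(X)$.
\begin{Th}[Elliott]\label{ell}
For every orthogonal projection $X\in{\cal A}$ there are integers $k_{S'}$,
indexed by the subsets $S'\subset\{1,\dots,d+\nu\}$ of even cardinality, such
that for every $S$ of even cardinality $j$
$$
b_{j}\ch_{S}(X)=\sum_{S'\supset S}\pm\,k_{S'}\Pf(\Theta_{S'\setminus S}).
$$
Here $b_{j}\neq0$ depends only on $j$, $b_{0}=1$, the signs depend only on
$S,S'$, and $\Pf(\Theta_{S'\setminus S})$ is the Pfaffian of the principal
submatrix, with $\Pf(\Theta_{\emptyset})=1$.
\end{Th}
See [E] and [PS], Sect.~5.7. This linear system for the $k_{S'}$ is triangular
with $\pm1$ on the diagonal. Each Pfaffian in it is zero or, up to sign, a minor
of $\Omega$. Since $P\in{\cal A}$ and ${\cal T}(P)=\NN(E)$, we conclude that
\begin{equation}\label{label}
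\NN(E)=k\cdot\mu,\qquad k\in\ZZ^{\kappa},\qquad|k|\leq C\max_{S}|\ch_{S}(P)|.
\end{equation}

The pointwise bounds (\ref{der}) for the derivatives of $P$ are powers of
$1/\eta$, and we need a power of $\ell$. To get it we approximate $P$ by
rational functions. Let $K$ be a large constant and put
$$
m:=\lceil KR\rceil,\qquad M:=\lceil Km^{1/\sigma}\rceil.
$$
Then $m\geq K\ell$ and $M\geq Km$. In the next two lemmas $c,C$ do not depend
on $K$.
\begin{Lm}\label{rat}
If $K$ is large enough, there are real trigonometric polynomials $q>0$ and
$p_{nn'}$, $n,n'\in\Lambda_{m}$, of degree at most $D:=CM^{\nu+3}$ in each
variable such that
$$
\|P(\cdot;n,n')-p_{nn'}/q\|_{C^{1}(\TT^{d})}\leq e^{-m/4}.
$$
\end{Lm}
{\bf Proof.}
We use the trapezoidal rule for the sign function (cf. [St]). Put
$t_{l}=e^{l/m}$ and
$$
Q(\lambda):=\frac12-\frac{1}{\pi m}\sum_{|l|\leq m^{2}}
\frac{t_{l}\lambda}{\lambda^{2}+t_{l}^{2}}
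=\frac12-\frac{\sgn\lambda}{2\pi m}\sum_{|l|\leq m^{2}}
\frac{1}{\cosh(l/m-\log|\lambda|)}.
$$
The Fourier transform of $1/\cosh$ is $\pi/\cosh(\pi\xi/2)$. By Poisson's
summation formula,
$\frac1m\sum_{l\in\ZZ}1/\cosh(l/m-s)=\pi+O(e^{-m})$ uniformly in $s\in\RR$.
For $s=\log|\lambda|$ the terms with $|l|>m^{2}$ contribute at most
$2e^{-m}(|\lambda|+1/|\lambda|)$. Since $\eta\leq|\lambda|\leq C$ on $\Sigma-E$,
\begin{equation}\label{ap1}
\|P(x)-Q(H(x)-E)\|\leq Ce^{\ell-m}.
\end{equation}
With $z_{l}=E+it_{l}$ we have
\begin{equation}\label{Q}
Q(H-E)=\frac12-\frac{1}{\pi m}\sum_{|l|\leq m^{2}}t_{l}\,{\rm Re}\,G(x,z_{l}).
\end{equation}
Here $\|G(x,z_{l})\|\leq\min\{1/\eta,1/t_{l}\}$, and second derivatives of $G$ in
$x$ are bounded by $C(\|G\|^{2}+\|G\|^{3})$. So second derivatives of $Q(H-E)$ are
bounded by $Cme^{2\ell}$. By (\ref{der}), (\ref{ap1}) and Landau's inequality,
the entries of $P-Q(H-E)$ have $C^{1}$-norm at most
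$C\sqrt m\,e^{2\ell-m/2}\leq\frac12e^{-m/4}$.

Let $V_{M}$ be the partial Fourier sum of $V$ of degree $M$ in each variable,
so that $\|V-V_{M}\|_{C^{2}}\leq Ce^{-cM}$. Let $\widetilde H(x)$ be the
restriction to $\Lambda_{M}$ of the operator (\ref{op2}) with $V_{M}$ in place of
$V$, and let $\widetilde G$ be its resolvent. For $n'\in\Lambda_{m}$ denote by
$\phi$ the restriction of $G(x,z_{l})e_{n'}$ to $\Lambda_{M}$. We have
$t_{l}\geq e^{-m}$, and the distance from $n'$ to the complement of $\Lambda_{M}$
is at least $M/2$. So Proposition \ref{green} gives, for every $x\in\TT^{d}$,
$$
\|(\widetilde H(x)-z_{l})\phi-e_{n'}\|\leq CM^{\nu}e^{-cM/2}+Ce^{m-cM}.
$$
Applying $\widetilde G(x,z_{l})$, whose norm is at most $e^{m}$, we obtain for
large $K$
$$
|G(x,z_{l};n,n')-\widetilde G(x,z_{l};n,n')|\leq e^{-cM}
\qquad(n,n'\in\Lambda_{m}).
$$
By (\ref{Q}) and the same formula for $\widetilde H$, the corresponding entries of
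$Q(H-E)$ and $Q(\widetilde H-E)$ differ by at most $Cme^{m-cM}$. Their second
derivatives are bounded by $Cme^{2m}$. By Landau's inequality their difference
has $C^{1}$-norm at most $Cme^{(3m-cM)/2}\leq\frac12e^{-m/4}$.

Finally, by Cramer's rule the entries of $Q(\widetilde H-E)$ have the form
$p_{nn'}/q$ with
$$
q(x)=\prod_{|l|\leq m^{2}}|\det(\widetilde H(x)-z_{l})|^{2}>0.
$$
The degrees of $p_{nn'}$ and $q$ are at most $2(2m^{2}+1)M(2M+1)^{\nu}$.\bx
\begin{Lm}\label{jac}
Let $f_{1},\dots,f_{s}$ be entries of $P$ with indices in $\Lambda_{m}$, and let
$1\leq l_{1}<\dots<l_{s}\leq d$. If $K$ is large enough, then
$$
\int_{\TT^{d}}\left|
\frac{\partial(f_{1},\dots,f_{s})}{\partial(x_{l_{1}},\dots,x_{l_{s}})}
\right|dx\leq CD^{d}.
$$
\end{Lm}
{\bf Proof.}
Replace each $f_{j}$ by its approximation $p_{j}/q$ from Lemma \ref{rat}.
By (\ref{der}) this changes the Jacobian by at most $Ce^{2d\ell-m/4}\leq1$.
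Fix the other $d-s$ variables and consider the map
$$
\Phi=(p_{1}/q,\dots,p_{s}/q):\ (-1/2,1/2)^{s}\longrightarrow[-2,2]^{s}.
$$
A solution of $\Phi=y$ at which the Jacobian does not vanish is a nondegenerate
solution of the system $p_{j}-y_{j}q=0$, $1\leq j\leq s$. In the variables
$\tan\pi x_{l_{j}}$, after clearing denominators, this is a system of $s$
polynomial equations of degree at most $2sD$. By B\'ezout's theorem it has at
most $(2sD)^{s}$ nondegenerate solutions. The area formula now bounds the
integral of the modulus of the Jacobian of $\Phi$ by $4^{s}(2sD)^{s}$. It remains
to integrate over the other variables.\bx

\medskip
\noindent
{\bf Proof of Theorem \ref{gen} (i).}
Clearly $|\ch_{\emptyset}(P)|\leq1$. Let $S$ have $j\geq2$ elements, of which
exactly $s$ do not exceed $d$. Multiplying out the matrices, we write $\ch_{S}(P)$
as the sum, over closed paths $0,n^{1},\dots,n^{j},n^{j+1}=0$ in $\ZZ^{\nu}$, of
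\begin{equation}\label{path}
\int_{\TT^{d}}P(x;0,n^{1})\sum_{\pi}\sgn(\pi)
\prod_{r=1}^{j}(\partial_{\pi_{r}}P)(x;n^{r},n^{r+1})\,dx.
\end{equation}
If a path leaves $\Lambda_{m}$, the total length of its steps exceeds $m$.
By (\ref{all}), all such paths together contribute at most
$Ce^{CR-cm}\leq1$, provided $K$ is large. We now fix $K$ and allow constants to
depend on it.

There are at most $Cm^{\nu j}$ other paths. Fix one of them. In (\ref{path})
collect the orderings $\pi$ in which the elements of $S$ greater than $d$ stand
in the same given places. The sum over such a group is the product of
\begin{itemize}
\item[--] a factor of modulus at most $(2m)^{j}$, coming from the entries of $P$
which are not differentiated in $x$, and
\item[--] a Jacobian of $s$ entries of $P$ as in Lemma \ref{jac} (this factor is
$1$ if $s=0$).
\end{itemize}
Therefore
$$
|\ch_{S}(P)|\leq Cm^{(\nu+1)j}D^{d}.
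$$
Since $m\leq C\ell^{1/\sigma}$ and $D\leq C\ell^{(\nu+3)/\sigma^{2}}$, the
right-hand side is at most $C\ell^{A}$ with $A=A(d,\nu,\sigma)$. The assertion
follows from (\ref{label}).\bx

\section{Proofs of Theorems \ref{gen} (ii), \ref{hom} and \ref{gap}.}
To pass from labels to homogeneity we follow the scheme used for small and
subcritical potentials in [DGL] and [LYZZ]: gaps with small labels are far apart,
and the other gaps are short. For the first of these facts we need a modulus of
continuity of $\NN$. Estimates of this kind are known, see [GS1] and [S]. We
include the short deduction from Definition \ref{ld}.
\begin{Lm}\label{ids}
If the large deviation estimate holds on $J$, then for $E\in J$ and all
sufficiently small $\delta$, uniformly in $E$,
$$
d\NN([E-\delta,E+\delta])\leq\exp(-c|\log\delta|^{\sigma}).
$$
\end{Lm}
{\bf Proof.}
Put $I=[E-\delta,E+\delta]$ and $N=\lfloor\frac12|\log\delta|\rfloor$. If $x$
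satisfies (\ref{good}), then (\ref{res}) with $z=E$ gives
$e_{0}=(H(x)-E)\phi-w$, whence
$$
\|1_{I}(H(x))e_{0}\|\leq\delta\|\phi\|+\|w\|\leq e^{-N}+CN^{\nu}e^{-\gamma N}.
$$
For the other $x$ the left-hand side is at most $1$. Squaring and integrating
over $x$ we get $d\NN(I)\leq2e^{-N^{\sigma}}$.\bx

\medskip
\noindent
{\bf Proof of Theorem \ref{gen} (ii).}
Constants may now depend also on $a$ and $\tau$. For a component $\Gamma$ of
$J\setminus\Sigma$ put $\eta_{\Gamma}:=\min\{|\Gamma|/2,1/3\}$. By part (i),
applied to the midpoint of $\Gamma$, the value of $\NN$ on $\Gamma$ is
$k_{\Gamma}\cdot\mu$ with
\begin{equation}\label{kG}
|k_{\Gamma}|\leq C|\log\eta_{\Gamma}|^{A}.
\end{equation}
Two components are separated by a point of $\Sigma$, which is the support of
$d\NN$. So $\NN$ takes different values on them, and $\Gamma\mapsto k_{\Gamma}$ is
injective. Hence at most $C|\log\eta|^{A\kappa}$ components satisfy
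$\eta_{\Gamma}\geq\eta$. Summation over dyadic ranges gives
\begin{equation}\label{tail}
\sum_{\eta_{\Gamma}\leq\eta}|\Gamma|\leq C\sqrt\eta\qquad(0<\eta<1/3).
\end{equation}

If $I\subset\Sigma$ there is nothing to prove. Otherwise let $\Gamma_{0}$ be a
longest component meeting $I$, and let $\Gamma$ be any other component meeting
$I$. By Lemma \ref{ids},
$$
0<|(k_{\Gamma}-k_{\Gamma_{0}})\cdot\mu|\leq d\NN(I)\leq
\exp(-c|\log\delta|^{\sigma}).
$$
Since $\eta_{\Gamma}\leq\eta_{\Gamma_{0}}$, it follows from (\ref{dio2}) and
(\ref{kG}) that
$|(k_{\Gamma}-k_{\Gamma_{0}})\cdot\mu|\geq c|\log\eta_{\Gamma}|^{-A\tau}$.
Thus, for small $\delta$,
$$
|\log\eta_{\Gamma}|\geq\exp(c|\log\delta|^{\sigma}).
$$
By (\ref{tail}), the total length of all these $\Gamma$ is at most
$\varepsilon(\delta)$, with a smaller $c$.

Finally, if $E\in\Sigma$, then $\Gamma_{0}$ lies on one side of $E$. So
$|\Gamma_{0}\cap I|\leq\delta$, and (\ref{main}) follows.\bx

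\medskip
We return to the operators (\ref{op1}). For them $L$ is continuous [B1], and
(\ref{dio}) implies (\ref{dio2}). The next lemma is standard.
\begin{Lm}\label{one}
If $\omega$ satisfies (\ref{dio}) and $L>0$ on a compact interval $J$, then
(\ref{op1}) satisfies the large deviation estimate on $J$.
\end{Lm}
{\bf Proof.}
Choose $\gamma\in(0,1)$ such that $L\geq2\gamma$ on $J$. For an interval
$\Lambda\subset\ZZ$ with $\#\Lambda$ points let $f_{\Lambda}(x,E)$ be the
determinant of the restriction of $H(x)-E$ to $\Lambda$, with $f_{\emptyset}=1$.
We use two known facts, valid for every Diophantine $\omega$ and uniform in
$E\in J$ (see [GS2], Prop.~2.11, and [GSV1], Sect.~2). There are
$\sigma,\sigma'\in(0,1)$ such that for all large $\#\Lambda$
$$
\log|f_{\Lambda}(x,E)|\geq L(E)\#\Lambda-(\#\Lambda)^{1-\sigma'}
$$
for $x$ outside a set of measure $\exp(-(\#\Lambda)^{\sigma})$. Moreover, for
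every $\epsilon>0$ and all $x$ and $\Lambda$,
$$
\log|f_{\Lambda}(x,E)|\leq(L(E)+\epsilon)\#\Lambda+C(\epsilon).
$$
Take $\epsilon=\gamma/6$. Let $N$ be large and let $x$ lie outside the
exceptional set for $\Lambda=[-N,N]$. By Cramer's rule, for
$-N\leq n\leq n'\leq N$,
$$
|G_{N}(x,E;n,n')|=\frac{|f_{[-N,n-1]}|\,|f_{[n'+1,N]}|}{|f_{[-N,N]}|}
\leq e^{-2\gamma(n'-n)+\gamma N/2}.
$$
This implies both inequalities (\ref{good}).\bx

\medskip
\noindent
{\bf Proofs of Theorems \ref{hom} and \ref{gap}.}
The set $Y$ of points of the convex hull of $\Sigma$ at which $L\geq L_{0}$ is
compact. Cover it by the interiors of finitely many compact intervals on which
$L>0$. By Lemma \ref{one}, Theorem \ref{gen} applies to each of them. There is
$\delta_{1}>0$ such that for every $E\in Y$ one of these intervals contains
$[E-\delta_{1},E+\delta_{1}]$. So (\ref{main}) follows from part (ii) of
Theorem \ref{gen}.

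If $L>0$ on $\Sigma$, take $L_{0}=\min_{\Sigma}L$. Then the left-hand side of
(\ref{main}) is at least $\delta/2$ for all $E\in\Sigma$ and all small $\delta$.
As it increases with $\delta$, the set $\Sigma$ is homogeneous. Theorem \ref{hom}
follows.

The closure of a gap $\Gamma$ as in Theorem \ref{gap} meets $Y$. Apart from
finitely many gaps, which affect only the constant $C$, we have
$|\Gamma|\leq\min\{\delta_{1},2/3\}$. Then $\Gamma$ lies in one of our intervals.
The coordinates of $\mu=(1,\omega)$ are rationally independent, so the label $k$
consists of the last $d$ coordinates of $k_{\Gamma}$. By (\ref{kG}),
$|k|\leq C|\log(|\Gamma|/2)|^{A}$. This is Theorem \ref{gap} with
$\alpha=1/A$.\bx

\medskip
\noindent
{\bf Proof of Corollary \ref{sum}.}
Let $\Sigma$ be one of the two spectra, and let $J$ contain its
$1$-neighbourhood. Let $\Gamma$ be a gap of length $\eta<\eta_{0}$, where
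$\eta_{0}$ is small. Suppose that another component of $J\setminus\Sigma$, at
least as long as $\Gamma$, lies within distance $2\eta$ of $\Gamma$. Then
Theorem \ref{gen} (ii) gives $\eta\leq\varepsilon(2\eta)$, which is false.

So, cutting $\Sigma$ at the finitely many gaps of length at least $\eta_{0}$, we
obtain finitely many compact sets of Newhouse thickness at least $2$. They have
positive diameters by Theorem \ref{hom}. Let $K_{1}\subset\Sigma_{1}$ and
$K_{2}\subset\Sigma_{2}$ be two such sets. By Newhouse's gap lemma ([PT],
Sect.~4.2; its proof applies to arbitrary compact sets), $K_{1}$ and $E-K_{2}$
are disjoint only if one of them lies in a component of the complement of the
other. Only finitely many components are long enough for this, and each of them
accounts for an interval of values of $E$. Hence $K_{1}+K_{2}$ is a finite union
of intervals, and so is $\Sigma_{1}+\Sigma_{2}$.\bx

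\medskip
\noindent
{\bf Proof of Corollary \ref{multi}.}
We apply Theorem \ref{gen} with an interval $J$ containing the $1$-neighbourhood
of $\Sigma$. Only (\ref{dio2}) in case (a) has to be checked. There $k\cdot\mu$
is a polynomial in $\omega$ of degree at most $\nu$ with integer coefficients.
If it is not identically zero, its maximum modulus on $[0,1]^{\nu}$ is at least
$c(\nu)$. By the Remez inequality for polynomials,
$$
|\{\omega\in[0,1]^{\nu}:\ |k\cdot\mu|<|k|^{-\tau}\}|\leq C(\nu)|k|^{-\tau/\nu}.
$$
For $\tau>\kappa\nu$ the sum of these measures over $k$ converges. By the
Borel--Cantelli lemma, (\ref{dio2}) holds for almost every $\omega$.\bx

\end{document}
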